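\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\HH{{\mathbb H}}
\def\Wi{\widetilde} \def\tr{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title{Expanding attractors on punctured torus bundles, and manifolds whose only Anosov flow is non-transitive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yang and Yu proved that the figure eight knot exterior supports a unique expanding attractor, and that the Franks--Williams manifold carries a unique non-transitive Anosov flow. We classify the expanding attractors on every hyperbolic once-punctured torus bundle, and the non-transitive Anosov flows on every manifold obtained by gluing two such bundles. We then turn to transitive flows. The Franks--Williams manifold carries one. On the other hand, infinitely many gluings of two copies of the figure eight sister carry exactly one Anosov flow, and this flow is non-transitive.
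\end{abstract}

\section{Introduction}

A basic problem about Anosov flows is to list those carried by a given closed $3$-manifold, up to orbit equivalence. It has been solved for only a few families, among them:
\begin{itemize}
\item torus bundles and circle bundles, by Plante \cite{Pl} and Ghys \cite{Gh};
\item certain graph manifolds, by Barbot \cite{Ba2};
\item Dehn surgeries on the figure eight knot, by Yu \cite{Yu}.
\end{itemize}
On a hyperbolic manifold the list is now known to be finite \cite{GL,BC}.

Less is known about toroidal manifolds with hyperbolic pieces. The best known example is the double $M_0$ of the figure eight knot exterior, on which Franks and Williams \cite{FW} found the first non-transitive Anosov flow. Yang and Yu \cite{YY} proved that it is the only non-transitive one, and treated the other gluings of the same two pieces. For general punctured torus bundles their classification of attractors has an unresolved case. They also asked which of these manifolds carry transitive flows. We resolve that case, and we find an infinite family on which all Anosov flows can be listed.

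\subsection{Main results}

Let $A\in SL(2,\ZZ)$ with $|\tr A|>2$. Let $N_A$ be the mapping torus of $A$ on $T^2$, with a neighborhood of the orbit of the origin removed. Every orientable hyperbolic once-punctured torus bundle has this form. There are two distinguished slopes on $\partial N_A$: the boundary $\lambda$ of the fiber $S$, and the \emph{degeneracy slope} $\sigma$ traced by the eigendirections of $A$. Their geometric intersection number $\Delta(\sigma,\lambda)$ is $1$ if $\tr A>2$ and $2$ if $\tr A<-2$. The DA (derived from Anosov) construction, applied to $A$ and to $A^{-1}$, gives two flows $Y^+$ and $Y^-$ on $N_A$. Their boundary periodic orbits represent the two orientations of $\sigma$.

Let $M=N_1\cup_T N_2$ be obtained from $N_1=N_{A_1}$ and $N_2=N_{A_2}$ by any gluing of their boundaries. We say that $M$ is of \emph{Franks--Williams type} if $\sigma_1=\sigma_2$ on $T$ and the two traces have the same sign. A \emph{marking} of such a manifold is a choice of one piece and of an orientation of $\sigma$. Each of the four markings $m$ gives a non-transitive Anosov flow $Z_m$, with a DA attractor in the chosen piece (Section \ref{ss.model}). Our orbit equivalences preserve the direction of the flow.

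\begin{theorem}\label{t.nontr}
The manifold $M$ carries a non-transitive Anosov flow if and only if it is of Franks--Williams type. In that case every such flow is orbit equivalent to some $Z_m$. The flows $Z_m$ and $Z_{m'}$ are orbit equivalent if and only if a homeomorphism of $M$ takes $m$ to $m'$.
\end{theorem}

The main step concerns a single piece. A flow on $N_A$ \emph{supports an expanding attractor} if it enters transversely along the boundary and its maximal invariant set is a transitive hyperbolic attractor of dimension two.

\begin{theorem}\label{t.attr}
Every flow on $N_A$ that supports an expanding attractor is orbit equivalent to $Y^+$ or $Y^-$, by a homeomorphism acting trivially on $H_1(\partial N_A)$.
\end{theorem}

Theorems \ref{t.nontr} and \ref{t.attr} answer Question 1.3(2) of \cite{YY}. Theorem 6.1 of that paper leaves open the case of a non-co-orientable attractor whose boundary orbits are parallel to $\lambda$. Schleimer and Segerman \cite{SS} recently proved that $N_A$ has a unique veering triangulation, also with the help of a count modulo two. They report work in progress by Yu on the case of positive odd trace. Veering triangulations describe pseudo-Anosov flows without perfect fits. Theorem \ref{t.attr} needs no hypothesis of that kind, and it allows incoherent attractors.

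The proof in \cite{YY} extends the attractor to a taut foliation of a Dehn filling. We argue differently.
\begin{enumerate}
\item The fiber has odd Euler characteristic. This forces the invariant foliations to turn an odd number of times along $\lambda$.
\item Up to sign, this number is the translation number of the commutator $\lambda$ on the circle at infinity of the orbit space. So the Milnor--Wood inequality is an equality, and the action of the fiber group is Fuchsian up to semi-conjugacy.
\item It follows that no periodic orbit lies in the fiber group, and we get a global section.
\end{enumerate}
From the global section onwards, and in the comparison of gluings, we follow \cite{YY}.

\subsection{Transitive flows}

\begin{theorem}\label{t.trans}
\begin{enumerate}
\item If $M$ is of Franks--Williams type with positive traces, then $M$ carries a transitive Anosov flow. In particular $M_0$ does.
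\item If both traces are odd and $M$ carries a transitive Anosov flow, then some slope $s$ on $T$ satisfies $\Delta(s,\lambda_1)=\Delta(s,\lambda_2)=1$.
\end{enumerate}
\end{theorem}

Pinsky and Salmoiraghi \cite{PS} have constructed transitive flows on certain gluings of two figure eight exteriors. Item 1 uses the surgeries of B\'eguin, Bonatti, Ma and Yu \cite{BBMY}, which are closely related to theirs. What we add is a choice of surgeries that makes the degeneracy slopes match. Item 2 is an obstruction, and together with Theorem \ref{t.nontr} it gives complete lists.

\begin{corollary}\label{c.main}
Let $M$ be of Franks--Williams type with odd negative traces and $\Delta(\lambda_1,\lambda_2)\ge 8$. Then every Anosov flow on $M$ is non-transitive, and is orbit equivalent to some $Z_m$.

In particular, let $M_n$ be obtained from two copies of the figure eight sister $N_A$, $A=-\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, by the gluing $\sigma\mapsto\sigma$, $\lambda\mapsto\lambda+2n\sigma$. For every $n\ge2$, the manifold $M_n$ carries exactly one Anosov flow up to orbit equivalence.
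\end{corollary}

Thus the uniqueness theorem of Yang and Yu holds on $M_n$ without the hypothesis of non-transitivity, while on $M_0$ that hypothesis cannot be removed. To our knowledge, the $M_n$ with $n\geq 2$ are the first closed $3$-manifolds shown to carry an Anosov flow but no transitive one.

\subsection{Further questions}

We do not classify the transitive flows when they exist. The gluing theorem of Barthelm\'e and Paulet \cite{BP} should be useful for this.

\begin{question}
Does $M_0$ carry exactly two Anosov flows? Does item 2 of Theorem \ref{t.trans} hold for even traces?
\end{question}

\section{Preliminaries}

\subsection{The orbit space}

Let $X$ be an Anosov flow on a closed orientable $3$-manifold with fundamental group $\Gamma$. We use the following results of Barbot and Fenley; see \cite{BM} and \cite{Fe}.

The space $P$ of orbits in the universal cover is a plane with transverse stable and unstable foliations, and $\Gamma$ acts on it preserving orientation. The stabilizer of a leaf is trivial or infinite cyclic. If $g\ne1$ fixes $p\in P$, then $p$ is its only fixed point on the two leaves through $p$. The plane is compactified equivariantly by a circle $\partial P$, in which every half-leaf has an end. Crossing leaves have four distinct, alternating ends. Half-leaves that make a perfect fit have the same end. A \emph{lozenge} is an open product region bounded by two half-leaves from each of two points, its \emph{corners}, where these four sides make two perfect fits.

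Label the half-leaves at $p$ by $j\in\ZZ/4$, in cyclic order and continuously in $p$. Let $Q_j(p)$ be the quadrant between the half-leaves $j$ and $j+1$. Each element of $\Gamma$ adds $0$ or $2$ to the labels. This defines a homomorphism $w:\Gamma\to\ZZ/2$, which vanishes exactly when the weak foliations are orientable.

We will apply the following extension of Matsumoto's theorem \cite{Ma} to $\partial P$.

\begin{theorem}[{\cite[Section 4, Theorem 4.17]{BIW}}]\label{t.mats}
Let $\pi_1S=\langle a,b\rangle$ act on a circle preserving orientation, and let $\Wi\lambda$ be the commutator of lifts of $a$ and $b$ to $\RR$. Its translation number lies in $[-1,1]$. If it is $\pm1$, then a continuous monotone map of degree one semi-conjugates the action to the action on $\partial\HH^2$ given by a finite area hyperbolic structure on the interior of $S$, suitably oriented.
\end{theorem}

\subsection{Tori and chains of lozenges}

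\begin{proposition}[{\cite{Ba1,BF}; see \cite[Proposition 5.3.5, Theorem 6.3.14]{BM}}]\label{p.chain}
Assume that $X$ is not a suspension. Let $T$ be an embedded torus which is either transverse to $X$, or is a JSJ torus with $\pi_1T$ malnormal in $\Gamma$. Then $T$ is incompressible. In the second case it can be isotoped to be transverse to both weak foliations, and transverse to $X$ outside finitely many periodic orbits, the \emph{tangent orbits}. A lift $\Wi T$ determines lozenges $L_i$, $i\in\ZZ$, with corners $p_i$ and $p_{i+1}$, such that:
\begin{enumerate}
\item At $p_i$, the lozenges $L_{i-1}$ and $L_i$ share a stable side, share an unstable side, or lie in opposite quadrants. In the last case we call $p_i$ an \emph{opposite corner}.
\item The projection of $\Wi T$ to $P$ consists of the lozenges, the shared sides and the opposite corners. The opposite corners are the tangent orbits, and elsewhere the projection is injective.
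\item The group $\pi_1T$ acts by shifting the indices. The kernel is generated by a primitive element $s$, which translates the orbits $p_i$ alternately forwards and backwards.
\end{enumerate}
\end{proposition}

In the second case, the references give a torus that is embedded except possibly along tangent orbits. If $\Wi T$ and $g\Wi T$ share an orbit, then $s$ and $gsg^{-1}$ have a common power, so $g\in\pi_1T$ by malnormality. The torus is therefore embedded, and hence isotopic to $T$.

Write $f^s,f^u$ for the foliations induced on $T$. The shared stable sides and the opposite corners give closed leaves of $f^s$ of slope $s$, and similarly for $f^u$. All lozenges after $p_i$ lie in the quadrant of $L_i$ at $p_i$, and all earlier ones lie in the quadrant of $L_{i-1}$. Consequently each lifted weak leaf meets $\Wi T$ in a connected set.

The peripheral subgroup of $N_A$ is malnormal. Hence $\pi_1T$ is malnormal in $\pi_1(N_1\cup_TN_2)$, and Proposition \ref{p.chain} applies to our manifolds.

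\subsection{Expanding attractors on the torus}\label{ss.surf}

Call a diffeomorphism $\varphi$ of $T^2$ of \emph{DA type} if its non-wandering set consists of an expanding attractor $\Lambda$ and a hyperbolic fixed source $z$. The stable manifolds foliate the wandering set $U$. The leaves are \emph{arches}, with both ends on $\Lambda$, and finitely many \emph{free separatrices}, which join $z$ to the boundary periodic points.

We use a theorem of Ruas and Bonatti--Jeandenans (\cite[Chapter 8]{BL}; see \cite[Theorem 2.3]{YY}). Collapse each closed arch to a point, and collapse the closed union of the free separatrices to a point. This semi-conjugates $\varphi$ to an isotopic pseudo-Anosov map, whose only possible singularity is the image of $z$, with one prong for each free separatrix. By the Poincar\'e--Hopf formula there are two prongs, so this map is a linear automorphism $B$, with $z$ sent to $0$. The attractor is obtained by splitting $T^2$ open along the unstable leaf of $0$, and each arch joins the two copies of a point. In particular $\varphi|_\Lambda$ depends only on $B$, up to a conjugacy that respects the pairs of ends of arches.

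\subsection{The model flows}\label{ss.model}

Choose the DA maps to commute with $-\mathrm{Id}$, to preserve the linear stable foliation, and to be homotheties near $0$. The boundary of $N_A$ is the space of wandering orbits. In polar coordinates $e^{t+i\theta}$ its foliation is
$$f^s=\ker(\cos\theta\,d\theta+\sin\theta\,dt).$$
The deck lattice is generated by the vertical vector $\sigma$ and a vector whose $\theta$-coordinate is $2\pi$ if $\tr A>2$, and $\pi$ if $\tr A<-2$. Accordingly $f^s$ consists of two Reeb annuli or of one.

Let $M$ be of Franks--Williams type, with a marking. On each piece take the DA flow whose boundary orbits have the chosen orientation, and reverse time on the unmarked piece. The reflection $\theta\mapsto-\theta$ preserves $f^s$. After using it if necessary, the gluing is isotopic to a map
$$(\theta,t)\mapsto(\theta+\pi/2,\ \kappa t+\gamma(\theta)),\qquad \kappa>0,$$
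where $\gamma'$ is any $\pi$-periodic function with a prescribed integral. We may take $\gamma'\sin\theta\cos\theta\le0$. The wedge product of the two defining forms is then
$$(\kappa\cos^2\theta+\sin^2\theta-\gamma'\sin\theta\cos\theta)\,d\theta\wedge dt\neq0.$$
So the two boundary foliations are transverse, and the glued flow $Z_m$ is Anosov \cite{FW,BBY}.

\section{Turning along the boundary torus}\label{s.turn}

In this section $X$ is an Anosov flow on a closed orientable manifold containing $N=N_A$, and $T=\partial N$ is in the position given by Proposition \ref{p.chain}. Put $G=\pi_1N$ and $F=\pi_1S=\langle a,b\rangle$, with $\lambda=[a,b]$. Put $d=\Delta(s,\lambda)$.

\subsection{A parity obstruction}

There are two framings of the tangent bundle along the curve $\partial S\subset T$. The \emph{flow framing} is $(X,E^s,E^u)$; the line bundles are trivial there because $\lambda$ is a commutator. The \emph{torus framing} consists of the tangent to the curve, its normal in $T$, and the normal to $T$. We choose signs so that the two framings give the same orientation.

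\begin{lemma}\label{l.parity}
These framings are not homotopic. Moreover $d\ne0$.
\end{lemma}

\begin{proof}
Cap off $S$ with a disk. Each framing extends the restriction of the tangent bundle to a rank three bundle over the closed torus. With the flow framing we get a sum $\RR\oplus E\oplus E'$ of line bundles. It is orientable, so $w_1(E)=w_1(E')$. Thus $w_2=w_1(E)^2$, which vanishes on an orientable surface. With the torus framing we get the sum of a trivial line and a plane bundle of Euler number $\chi(S)=-1$, so $w_2\ne0$. This proves the first claim.

If $d=0$, we may take $\partial S$ to be a closed leaf of $f^s$ or $f^u$. If this leaf is transverse to the flow, then $X$ is transverse to $T$, and $E^s$ or $E^u$ projects along $X$ to the tangent of the leaf. If it is a tangent orbit, then $X$ is tangent to it and $E^s$ is transverse to $T$. In both cases the two framings agree up to homotopy and a constant rotation, which is a contradiction.
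\end{proof}

Exchanging $a$ and $b$ if necessary, we have $\lambda p_0=p_m$ with $m>0$. Choose integers $j_i$ with $L_i\subset Q_{j_i}(p_i)$ and $|j_i-j_{i-1}|\le1$. Equality $j_i=j_{i-1}$ holds exactly at the opposite corners. Since $w(\lambda)=0$, the \emph{turning number}
$$r=(j_m-j_0)/4$$
is an integer. The differences $j_i-j_{i-1}$ are invariant under $\pi_1T$. Hence $4r=dc$, where $c$ is their sum over one period of the action of $\pi_1T$.

\begin{lemma}\label{l.turn}
If $T$ is transverse to $X$, or if $w$ is nonzero on $\pi_1T$, then $r\ne0$.
\end{lemma}

\begin{proof}
In the second case $w(s)=0$, so a generator of $\pi_1T/\langle s\rangle$ adds $2$ to the labels. Thus $c\equiv2\pmod4$, and $r\neq0$ because $d\ne0$.

In the first case $\Wi T$ embeds in $P$. Draw a $\lambda$-invariant curve through the successive lozenges, crossing each shared side near its corner. We can keep its tangent in the closed quadrant of directions $j_i$ while it is in $L_i$. Over one period, the tangent then turns $r$ times relative to $(f^s,f^u)$. The curve projects to an embedded core of the annulus $\Wi T/\langle\lambda\rangle$, so it is regularly homotopic to the lift of $\partial S$. The two framings therefore differ by $r$ times the generator of $\pi_1SO(3)$, and $r$ is odd by Lemma \ref{l.parity}.
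\end{proof}

\subsection{The action on the circle at infinity}

\begin{proposition}\label{p.fuchs}
Suppose $r\ne0$. Then $r=\pm1$, and there is a continuous monotone map $\Pi:\partial P\to\partial\HH^2$ of degree one with the following properties.
\begin{enumerate}
\item It is equivariant for an action of $G$ on $\partial\HH^2$, in which $F$ acts as a Fuchsian group of finite coarea.
\item If $h\in G$ fixes a point of $\partial\HH^2$ that is also fixed by some $g\in F\setminus\{1\}$, then $h$ commutes with $g$.
\item If $p_0$ is an opposite corner, then $\Pi$ sends the closed arc of $\partial P$ bounding $Q_{j_0+r}(p_0)$ to the fixed point of $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\partial P=\RR/\ZZ$. For half-leaves starting in one product rectangle, ends with different labels are distinct, and occur in the cyclic order of the labels. Since $P$ is simply connected, the ends can therefore be lifted to numbers $e_j(p)$, $j\in\ZZ$, such that $e_{j+4}=e_j+1$ and
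$$e_j(p)<e_{j+1}(q)\quad\text{whenever $p$ and $q$ lie in a product rectangle.}$$
These lifts are unique up to adding a common integer. So each lift $\Wi g$ of an element of $\Gamma$ satisfies $\Wi g\,e_j(p)=e_{j+k}(gp)$ for a constant $k$. This constant is additive under composition. The commutator $\Wi\lambda$ of lifts of $a$ and $b$ thus has $k=0$.

The perfect fits of $L_i$ give
$$I_i:=[e_{j_i}(p_i),\,e_{j_i+1}(p_i)]=[e_{j_i-1}(p_{i+1}),\,e_{j_i+2}(p_{i+1})].$$
Indeed, corresponding endpoints agree modulo $\ZZ$, and comparison with a point inside $L_i$ shows that they differ by less than $1$. It follows that $I_{i+1}\subset I_i$. The lift $\lambda'=\Wi\lambda+r$ sends $I_0$ to $I_m\subset I_0$, so it has a fixed point. Hence $\Wi\lambda$ has translation number $-r$. Theorem \ref{t.mats} gives $r=\pm1$ and an $F$-equivariant map $\Pi$.

The group $F$ has no finite orbit in $\partial P$, so it has a unique minimal set $K$. The nontrivial fibers of $\Pi$ are the closures of the components of $\partial P\setminus K$. Since $F$ is normal in $G$, the group $G$ preserves $K$, and its action descends to $\partial\HH^2$. This proves item 1.

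In item 2, the elements $g$ and $hgh^{-1}$ of the Fuchsian group $F$ have a common fixed point. So $h$ normalizes the maximal cyclic subgroup of $F$ containing $g$, and $hgh^{-1}=g^{\pm1}$. The minus sign is impossible in the torsion-free Kleinian group $G$.

For item 3, suppose $r=1$; the other case is symmetric. The arc in question lifts to $J=[e_{j_0+1}(p_0),e_{j_0+2}(p_0)]$, which lies just above $I_0$. Since $p_m$ is an opposite corner, $\lambda'J\subset I_{m-1}\subset I_0$. So $\lambda'x\le x$ on $J$. Now consider the corresponding lifts for the action on $\partial\HH^2$. A commutator of two lifted circle homeomorphisms always satisfies $\Wi\lambda y>y-1$ at some point \cite{EHN}. Since $\lambda$ is parabolic, this gives $\lambda'y>y$ everywhere except over its fixed point. As $\Pi$ is monotone, it must send $J$ to that fixed point.
\end{proof}

\section{Expanding attractors on $N_A$}

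Let $X$ be a flow on $N=N_A$ that supports an expanding attractor $\Lambda$. Up to orbit equivalence, $(N,X)$ embeds in an Anosov flow on a closed orientable manifold \cite[Theorem 1.12]{BBY}. So Section \ref{s.turn} applies, and $r\neq0$. In particular the chain has shared sides of both kinds, and the closed leaves of $f^s$ have slope $s$. Let $u:G\to\ZZ$ be the fibration class, whose kernel is $F$.

\subsection{Global section}

\begin{proposition}\label{p.nozero}
The class $u$ is nonzero on every periodic orbit of $\Lambda$, and always has the same sign.
\end{proposition}

\begin{proof}
Let $\Lambda_P\subset P$ be the set of orbits over $\Lambda$ in the lift of $N$ stabilized by $G$. Suppose that $g\in F\setminus\{1\}$ fixes $p\in\Lambda_P$. After squaring, $g$ fixes the four half-leaves at $p$.

If a stable separatrix of this orbit missed $\Lambda$, it would meet $T$ in a closed leaf of $f^s$. This is impossible, since $|u(s)|=d\neq0$. So $\Lambda_P$ accumulates at $p$ along both stable half-leaves. It contains whole unstable leaves, and periodic orbits are dense in it. Hence every quadrant at $p$ contains periodic points of $\Lambda_P$ arbitrarily close to $p$.

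The map $\Pi$ sends the four ends at $p$ to fixed points of $g$, of which there are at most two. So it collapses the arc $J$ of some quadrant $Q_j(p)$ to a fixed point of $g$. Choose a periodic point $q\in\Lambda_P\cap Q_j(p)$ so close to $p$ that $q$ and $gq$ lie in one product rectangle around $p$. Let $h\in G\setminus\{1\}$ fix $q$ and its half-leaves. The half-leaf of $q$ with label $j$ stays in $Q_j(p)$, so it ends in $J$. Thus $h$ fixes $\Pi(J)$, and commutes with $g$ by Proposition \ref{p.fuchs}.

It follows that $h$ fixes $gq$. It then fixes the point where the stable leaf of $gq$ crosses the unstable leaf of $q$. This point is not $q$, which is a contradiction. So $u$ never vanishes on a periodic orbit.

The graph of a Markov partition of $\Lambda$ is strongly connected. If $u$ took both signs, there would be loops of both signs based at one vertex. A suitable concatenation of them would give a periodic orbit with $u=0$.
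\end{proof}

Replacing $A$ by $A^{-1}$ if necessary, we assume that the sign is positive. Fill $N$ along $\lambda$, and extend $X$ over the solid torus with one repelling orbit on which $u=1$. The chain recurrent set of the new flow is hyperbolic, and $u$ is positive on every periodic orbit. By Fried's criterion \cite{Fr1}, there is a global section dual to $u$. It is connected with fundamental group $\ker u\cong\ZZ^2$, so it is a torus. The return map $\varphi$ is of DA type, and its linear part is conjugate to $A$ in $SL(2,\ZZ)$.

\subsection{Diffeomorphisms of DA type}

We keep the notation of Section \ref{ss.surf}.

\begin{lemma}\label{l.ext}
Let $\varphi,\varphi'$ be of DA type, and let $\chi:\Lambda\to\Lambda'$ and $\eta:U\to U'$ be conjugacies. Suppose that $\eta$ sends leaves to leaves, and that $\chi$ sends the ends in $\Lambda$ of each leaf to the ends of its image. Then $\chi$, $\eta$ and $z\mapsto z'$ together form a homeomorphism.
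\end{lemma}

\begin{proof}
Let $C\subset U$ be a compact set whose iterates cover $U$. Near each point of $C$ we can choose an end $x(y)\in\Lambda$ of the leaf through $y$, continuously in $y$. Near a free separatrix, we take the end that is close to its boundary periodic point. Then $\chi(x(y))$ is such a choice for $\eta(y)$. By compactness, the stable distances from $y$ to $x(y)$ and from $\eta(y)$ to $\chi(x(y))$ are bounded on $C$.

A sequence in $U$ converging to a point of $\Lambda$ has the form $\varphi^{k_n}(y_n)$, with $y_n\in C$ and $k_n\to+\infty$. It is asymptotic to $\varphi^{k_n}(x(y_n))$, and its $\eta$-image is asymptotic to $\chi(\varphi^{k_n}(x(y_n)))$. This gives continuity on $\Lambda$. A sequence converging to $z$ has $k_n\to-\infty$, so its image converges to $z'$. Finally, a continuous bijection of $T^2$ is a homeomorphism.
\end{proof}

\subsection{End of the proof of Theorem \ref{t.attr}}

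Let $\varphi'$ be the DA map of $A$. Section \ref{ss.surf} gives a conjugacy $\chi:\Lambda\to\Lambda'$, lying over an element of $SL(2,\ZZ)$, which matches the leaves of $U$ with those of $U'$.

The torus $U/\varphi$ is a union of Reeb annuli, whose closed leaves come from the free separatrices. The leaves near a free separatrix are parametrized by the unstable manifold of its boundary periodic point. So $\chi$ conjugates the holonomies of corresponding closed leaves. Near a closed leaf, a foliation is the suspension of its holonomy. We can therefore define an equivariant homeomorphism $\eta$ between invariant neighborhoods of the free separatrices, with boundaries transverse to the leaves, which sends each leaf into its partner. What remains of each arch is a compact segment. In $U/\varphi$ these segments fill annuli foliated as products, and we extend $\eta$ along them.

By Lemma \ref{l.ext}, $\varphi$ and $\varphi'$ are conjugate by an orientation preserving homeomorphism. Suspending it gives an orbit equivalence of the filled flows. Each boundary torus meets every wandering orbit once, so after sliding along orbits we get an orbit equivalence from $(N,X)$ to $(N,Y^+)$. It preserves $u$ and the oriented slope $\lambda$, so its action on $H_1(T)$ is unipotent. By Mostow rigidity this action has finite order, so it is trivial. \qed

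\section{Non-transitive Anosov flows}

We prove Theorem \ref{t.nontr}. Existence was shown in Section \ref{ss.model}.

\subsection{Decomposition}

Let $X$ be a non-transitive Anosov flow on $M$. By Brunella \cite{Br} (see also \cite[Lemma 5.1]{YY}), its basic sets are separated by disjoint incompressible transverse tori, no two of which are parallel. Every incompressible torus in $M$ is isotopic to $T$. So we may assume that $T$ is transverse, that $N_1$ supports an expanding attractor, and that $N_2$ supports one for the reversed flow.

By Theorem \ref{t.attr}, $X$ is orbit equivalent to a DA flow and a reversed DA flow, glued by a homeomorphism in the given isotopy class. In particular $f^s$ and $f^u$ consist of Reeb annuli, with closed leaves of slopes $\sigma_1$ and $\sigma_2$. Since $r\neq0$, the chain has shared sides of both kinds, so $\sigma_1=s=\sigma_2$.

A single lozenge does not give a Reeb annulus, because a transversal crosses it from side to side. Hence two consecutive corners cannot both have shared stable sides, nor both have shared unstable sides. The two kinds of corner therefore alternate. So $f^s$ and $f^u$ have the same number of Reeb annuli, the traces have the same sign, and $M$ is of Franks--Williams type.

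The corners of the two kinds are the boundary periodic orbits of the attractor and of the repeller. By Proposition \ref{p.chain} they run in opposite directions. Define the marking of $X$ by the attracting piece and the direction of its boundary orbits. We have shown that the marking determines the flows on both pieces.

\subsection{Comparing two gluings}

It remains to show that flows with the same marking are orbit equivalent. The last assertion of the theorem then follows, because an orbit equivalence carries marking to marking.

Consider two such flows, obtained from the same pieces by isotopic gluings $\Psi_1,\Psi_2:\partial N_2\to\partial N_1$. Choose lifts $\Wi\Psi_1,\Wi\Psi_2$ to the universal covers, equivariant for the same isomorphism of fundamental groups. Each sends the successive lifts of closed leaves of $f^u$ into successive Reeb strips of $f^s$. We can shift these strips by one. For negative trace a deck transformation does so. For positive trace we use the symmetry $-\mathrm{Id}$ of the DA flow, which acts on the boundary by $\theta\mapsto\theta+\pi$. So we may assume that $\Wi\Psi_1$ and $\Wi\Psi_2$ send each lifted closed leaf into the same strip.

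Each Reeb strip of $f^s$ consists of two lozenges and their shared side, and each lozenge is a product. Therefore a lifted leaf $l$ of $f^s$ meets $\Wi\Psi_1(l')$ if and only if it meets $\Wi\Psi_2(l')$, for every lifted leaf $l'$ of $f^u$. Each intersection is at most one point. As in \cite{YY}, put
$$\Wi h_1\big(l\cap\Wi\Psi_1(l')\big)=l\cap\Wi\Psi_2(l'),\qquad \Wi h_2=\Wi\Psi_2^{-1}\,\Wi h_1\,\Wi\Psi_1 .$$
These are homeomorphisms commuting with the deck groups. The first preserves every lifted leaf of $f^s$, and the second preserves every lifted leaf of $f^u$. Let $h_1,h_2$ be the induced maps of the tori.

The cyclic cover of $\partial N_i$ corresponding to $\lambda_i$ is the wandering set of the DA map. On it, $\Wi h_i$ induces a self-conjugacy that preserves every leaf. Lemma \ref{l.ext}, with $\chi$ the identity, extends this over the torus. After suspending and sliding along orbits, we get a self orbit equivalence of the flow on $N_i$ that restricts to $h_i$. Since $h_1\Psi_1=\Psi_2h_2$, these two maps form an orbit equivalence between the glued flows. \qed

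\section{Transitive Anosov flows}

\subsection{Proof of item 1 of Theorem \ref{t.trans}}

We use Fried surgery \cite{Fr2} in the following form; see \cite[Section 2]{BBMY}. Suppose that a periodic orbit of a transitive Anosov flow has positive multipliers, and lies on a surface that gives it the same framing as its stable manifold. Cut along the surface and reglue by any power of the Dehn twist about the orbit. The new manifold carries a transitive Anosov flow, by Shannon's theorem \cite{Sh}. The surgery leaves the other orbits and their framings unchanged, and the core is again a periodic orbit.

Take a hyperbolic surface of genus two, cut by a geodesic into two one-holed tori. Choose it so that each half contains simple closed geodesics $a,b$ meeting once, orthogonally. On each half choose a unit vector field tangent to $a$ and normal to $b$. The angle with this field identifies the unit tangent bundle of the half with $S\times\RR/2\pi\ZZ$. The geodesic flow has the four orbits
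$$a\times\{0\},\qquad b\times\{\pi/2\},\qquad a\times\{\pi\},\qquad b\times\{3\pi/2\}.$$
The stable foliation is transverse to the circle factor, so their stable framings agree with those of the level surfaces. For the same reason, an orbit $s$ over the separating geodesic has the framing given by the separating torus. It winds once around the circle factor, since $\chi(S)=-1$. So if we use $s$ as the trivial section of the boundary, each piece has monodromy $\tau^{\pm1}$, where $\tau$ is the boundary twist.

As in \cite{BBMY}, perform surgery on $s$ to match the fibers of the two pieces, and pass to the $k$-fold cyclic cover of the resulting surface bundle. Each piece now has monodromy $\tau^{\pm k}$ and contains $4k$ horizontal orbits, alternately over $a$ and $b$. Let $\alpha,\beta$ be the Dehn twists about $a,b$. Surgery on these orbits produces the monodromy
$$\tau^{\pm k}\alpha^{n_1}\beta^{n_2}\cdots\alpha^{n_{4k-1}}\beta^{n_{4k}},$$
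with arbitrary integers $n_i$, chosen independently in the two pieces. We treat the sign $-$; the other sign is its mirror image.

Put $D=\alpha\beta\alpha$. Then $D^2$ is central, $D^4=\tau$ and $\alpha D=D\beta$. Hence
$$\tau^{-k}\alpha^{n_1}\beta^{n_2}\cdots\beta^{n_{4k}}=\prod_{i=1}^{4k}\alpha^{n_i}D^{-1},
\quad\text{which is conjugate to}\quad \prod_{i=1}^{4k}\alpha^{n_i-2}\beta^{-1}.$$
Every matrix of trace greater than $2$ is conjugate in $SL(2,\ZZ)$ to the image of a positive word in $\alpha$ and $\beta^{-1}$ containing both letters. These two twists preserve a common quadrant of directions, so such a word has fractional Dehn twist coefficient zero. That is, its trivial section is the degeneracy slope. Up to conjugacy the word is a product of factors $\alpha^e\beta^{-1}$. The relation
$$\beta^{-1}=\alpha\beta^{-1}\alpha^{-1}\beta^{-1}\alpha$$
lets us increase the number of factors by one, if we allow $e\in\ZZ$. (This is the familiar blow-up of a cycle of curves.) So for all large $k$ the word has the form above.

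Orient $M$ and its slope $\sigma$. We have shown that both oriented pieces of $M$ can be realized, with $s=\sigma$. The gluing obtained differs from that of $M$ by a power of the twist about $s$, which a last surgery on $s$ removes. \qed

For the figure eight knot one can take $k=1$, since $\tau^{-1}\alpha^7\beta\alpha^2\beta^2$ is conjugate to $\alpha\beta^{-1}$.

\subsection{Proof of item 2 of Theorem \ref{t.trans}}

Let $X$ be a transitive Anosov flow on $M$, and put $T$ in the position of Proposition \ref{p.chain}. Since $T$ separates, it is not transverse to $X$. So we may assume that $p_0$ is an opposite corner. Let $\Wi N_1,\Wi N_2$ be the lifts of the pieces adjacent to $\Wi T$. We apply Section \ref{s.turn} to both, adding subscripts, and orient $\lambda_1$ and $\lambda_2$ so that both shift the chain forwards. We know that $d_i\ne0$, and we will show that $d_i=1$.

\begin{lemma}\label{l.orient}
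The weak foliations are orientable.
\end{lemma}

\begin{proof}
Suppose that $w$ is nonzero on $\pi_1T$. By Lemma \ref{l.turn}, the numbers $r_i=d_ic/4$ are nonzero, and they have the same sign. By Proposition \ref{p.fuchs} they are equal, say to $r$. Let $\rho$ be the stable half-leaf bounding $Q=Q_{j_0+r}(p_0)$, and let $J$ be the arc of $Q$. In $\Wi M$, this half-leaf starts into one of the two pieces, say $\Wi N_1$.

The image of $\rho$ in $M$ contains arbitrarily large leafwise disks. So its closure contains a whole stable leaf, which is dense by transitivity. Therefore $\rho$ leaves $\Wi N_1$ through some $g\Wi T$ with $g\in G_1$. We have $g\notin\pi_1T$, because the stable leaf of $p_0$ meets $\Wi T$ only along $p_0$.

By malnormality, $s'=gsg^{-1}$ does not fix this stable leaf. So $\rho$ passes through one of the lozenges $gL_i$, and crosses an unstable side of it. The unstable leaf containing that side enters $Q$ through $\rho$ and cannot leave, so it has an end in $J$. This end is fixed by $s'$. By items 3 and 2 of Proposition \ref{p.fuchs}, applied to $N_1$, the element $s'$ fixes the fixed point of $\lambda_1$ and commutes with $\lambda_1$. Malnormality gives $s'\in\pi_1T$, and then $g\in\pi_1T$. This is a contradiction.

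So $w$ vanishes on $\pi_1T$. Its restriction to $F_i$ is a class in $H^1(S;\ZZ/2)$ fixed by $A_i$. It is zero, because $\det(A_i-\mathrm{Id})=2-\tr A_i$ is odd. The groups $F_1$, $F_2$ and $\pi_1T$ generate $\pi_1M$, so $w=0$.
\end{proof}

From now on we fix one piece and drop the subscript. Let $R$ be the number of Reeb annuli of $f^s$. It is even, by Lemma \ref{l.orient}. The next two lemmas finish the proof. The first uses a counting quasimorphism in the style of Brooks.

\begin{lemma}\label{l.reeb}
We have $dR\le3$. In particular, if $R>0$ then $d=1$.
\end{lemma}

\begin{proof}
The stable leaf space of $\Wi M$ is a simply connected $1$-manifold, possibly non-Hausdorff. Two leaves $x,y$ are joined in it by a canonical path. This is a finite sequence of transverse intervals, separated by \emph{jumps} between non-separated leaves.

Each Reeb strip in a translate $g\Wi T$, $g\in G$, is bounded by two non-separated stable leaves. Give the jump between them weight $+1$ in the direction in which $g\lambda g^{-1}$ shifts the strips, and weight $-1$ in the other direction. Give all other jumps weight $0$. A leaf bounding such a strip is fixed by $gsg^{-1}$, so by malnormality it determines $g\Wi T$. Thus the weights are well defined and $G$-invariant. Let $\Phi(x,y)$ be the total weight of the path from $x$ to $y$.

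For three leaves $x,y,z$, the three paths form a tripod. Every jump occurs twice, in opposite directions, except for jumps among at most three leaves at the center. These leaves are non-separated from one common side. Two jumps among them share a leaf $l$. If both had nonzero weight, they would come from two Reeb strips adjacent to $l$ in the same translate of $\Wi T$. Such strips lie on opposite sides of $l$, which is impossible. Hence
$$|\Phi(x,y)+\Phi(y,z)+\Phi(z,x)|\le1.$$

Let $x$ be the stable leaf of $p_0$, and put $\psi(g)=\Phi(x,gx)$. Then $\psi(g^{-1})=-\psi(g)$ and $|\psi(gh)-\psi(g)-\psi(h)|\le1$. It follows that $|\psi(\lambda)|=|\psi(aba^{-1}b^{-1})|\le3$.

Each stable leaf meets $\Wi T$ in a connected set, so the leaf space of the lift of $f^s$ embeds in the stable leaf space as a connected open subset. The path from $x$ to $\lambda x$ lies in this subset. Its jumps are exactly those across the $dR$ Reeb strips between $x$ and $\lambda x$. Thus $\psi(\lambda)=dR$.
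\end{proof}

\begin{lemma}\label{l.noreeb}
If $R=0$, then $d=1$.
\end{lemma}

\begin{proof}
Along $T$, both $X$ and the direction of $f^s$ are nowhere zero sections of the oriented weak stable plane field. The number of turns of $X$ relative to $f^s$ defines a homomorphism $\omega:H_1(T)\to\ZZ$. The two directions are parallel along a tangent orbit, so $\omega(s)=0$. Therefore $d$ divides $\omega(\lambda)$.

Since $R=0$ and $d\ne0$, we can choose $\lambda=\partial S$ to be a simple closed curve transverse to $f^s$. Its push-off along $f^s$ stays in $T$ and has linking number zero with it. So its push-off along $X$ has linking number $\pm\omega(\lambda)$.

By Mitsumatsu \cite{Mi} and Eliashberg--Thurston \cite{ET}, $X$ is tangent to a positive and a negative contact structure, both tight. Pushing them backwards by the flow, we may assume that both are close to the weak stable plane field, and hence transverse to $\lambda$. The field $X$ is a nowhere zero section of each, and they induce opposite orientations of $M$. So the two self-linking numbers of $\lambda$ are $\omega(\lambda)$ and $-\omega(\lambda)$, in some order. In a tight contact structure, the self-linking number is at most $-\chi(S)=1$ and has the parity of $\chi(S)$ \cite{El}. Hence $|\omega(\lambda)|=1$, and $d=1$.
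\end{proof}

\subsection{Proof of Corollary \ref{c.main}}

Choose a basis $\mu,\lambda_1$ of $H_1(T)$ with $\mu\cdot\lambda_1=1$ and $\sigma=2\mu+\lambda_1$. Orient $\lambda_2$ so that $\sigma\cdot\lambda_2=2$. Then $\lambda_2-\lambda_1$ is a multiple of $\sigma$, and an even multiple because $\lambda_2$ is primitive. Write $\lambda_2=\lambda_1+2n\sigma$. We have $\Delta(\lambda_1,\lambda_2)=4|n|$, so $|n|\ge2$.

A slope with $\Delta(s,\lambda_1)=1$ has the form $s=\mu+k\lambda_1$. It satisfies
$$\Delta(s,\lambda_2)=|1+2n(1-2k)|\ge3.$$
By Theorem \ref{t.trans} there is no transitive Anosov flow on $M$, and Theorem \ref{t.nontr} lists the others.

For $A=-\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, each of the matrices $\left(\begin{smallmatrix}1&-1\\0&-1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ conjugates $A$ to $A^{-1}$. They give homeomorphisms of $N_A$ that send $(\sigma,\lambda)$ to $(-\sigma,-\lambda)$ and to $(-\sigma,\lambda)$ respectively. The first commutes with the gluing of $M_n$ up to isotopy, so it gives a homeomorphism of $M_n$ that preserves the pieces and reverses $\sigma$. The second conjugates the gluing to its inverse, so it gives a homeomorphism that exchanges the pieces. Thus all four markings are equivalent, and $M_n$ carries exactly one Anosov flow. These manifolds are pairwise distinct, since $\Delta(\lambda_1,\lambda_2)=4n$ is a topological invariant. \qed

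\begin{thebibliography}{BBMY}
\bibitem[Ba1]{Ba1} T. Barbot, \emph{Mise en position optimale de tores par rapport \`a un flot d'Anosov.} Comment. Math. Helv. 70 (1995).
\bibitem[Ba2]{Ba2} T. Barbot, \emph{Generalizations of the Bonatti--Langevin example of Anosov flow and their classification up to topological equivalence.} Comm. Anal. Geom. 6 (1998).
\bibitem[BBMY]{BBMY} F. B\'eguin, C. Bonatti, B. Ma, B. Yu, \emph{Construction of Anosov flows on fibered hyperbolic 3-manifolds.} arXiv:2603.06105.
\bibitem[BBY]{BBY} F. B\'eguin, C. Bonatti, B. Yu, \emph{Building Anosov flows on 3-manifolds.} Geom. Topol. 21 (2017).
\bibitem[BC]{BC} J. Bowden, V. Colin, \emph{On the finiteness of Anosov flows on 3-manifolds via contact geometry.} arXiv:2609.03700.
\bibitem[BF]{BF} T. Barbot, S. Fenley, \emph{Pseudo-Anosov flows in toroidal manifolds.} Geom. Topol. 17 (2013).
\bibitem[BIW]{BIW} M. Burger, A. Iozzi, A. Wienhard, \emph{Higher Teichm\"uller spaces: from $SL(2,\RR)$ to other Lie groups.} arXiv:1004.2894.
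\bibitem[BL]{BL} C. Bonatti, R. Langevin, with E. Jeandenans, \emph{Diff\'eomorphismes de Smale des surfaces.} Ast\'erisque 250 (1998).
\bibitem[BM]{BM} T. Barthelm\'e, K. Mann, \emph{Pseudo-Anosov flows: a plane approach.} arXiv:2509.15375.
\bibitem[BP]{BP} T. Barthelm\'e, N. Paulet, \emph{Uniqueness of gluings and virtual finiteness of pseudo-Anosov flows on graph manifolds.} arXiv:2608.13526.
\bibitem[Br]{Br} M. Brunella, \emph{Separating the basic sets of a nontransitive Anosov flow.} Bull. London Math. Soc. 25 (1993).
\bibitem[EHN]{EHN} D. Eisenbud, U. Hirsch, W. Neumann, \emph{Transverse foliations of Seifert bundles and self homeomorphism of the circle.} Comment. Math. Helv. 56 (1981).
\bibitem[El]{El} Y. Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work.} Ann. Inst. Fourier 42 (1992).
\bibitem[ET]{ET} Y. Eliashberg, W. Thurston, \emph{Confoliations.} Univ. Lecture Ser. 13, Amer. Math. Soc. (1998).
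\bibitem[Fe]{Fe} S. Fenley, \emph{Ideal boundaries of pseudo-Anosov flows and uniform convergence groups with connections and applications to large scale geometry.} Geom. Topol. 16 (2012).
\bibitem[Fr1]{Fr1} D. Fried, \emph{The geometry of cross sections to flows.} Topology 21 (1982).
\bibitem[Fr2]{Fr2} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps.} Topology 22 (1983).
\bibitem[FW]{FW} J. Franks, B. Williams, \emph{Anomalous Anosov flows.} Lecture Notes in Math. 819, Springer (1980).
\bibitem[Gh]{Gh} \'E. Ghys, \emph{Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles.} Ergodic Theory Dynam. Systems 4 (1984).
\bibitem[GL]{GL} D. Gabai, L. Q. Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds.} arXiv:2610.24190.
\bibitem[Ma]{Ma} S. Matsumoto, \emph{Some remarks on foliated $S^1$ bundles.} Invent. Math. 90 (1987).
\bibitem[Mi]{Mi} Y. Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds.} Ann. Inst. Fourier 45 (1995).
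\bibitem[Pl]{Pl} J. Plante, \emph{Anosov flows, transversely affine foliations, and a conjecture of Verjovsky.} J. London Math. Soc. 23 (1981).
\bibitem[PS]{PS} T. Pinsky, F. Salmoiraghi, \emph{New Anosov flows via bicontact structures.} arXiv:2603.22250.
\bibitem[Sh]{Sh} M. Shannon, \emph{Dehn surgeries and smooth structures on 3-dimensional transitive Anosov flows.} Thesis, Dijon (2020).
\bibitem[SS]{SS} S. Schleimer, H. Segerman, \emph{Veering triangulations of once-punctured torus bundles are unique.} arXiv:2610.32771.
\bibitem[Yu]{Yu} B. Yu, \emph{Anosov flows on Dehn surgeries on the figure-eight knot.} Duke Math. J. 172 (2023).
\bibitem[YY]{YY} J. Yang, B. Yu, \emph{Classifying expanding attractors on figure eight knot complement space and non-transitive Anosov flows on Franks-Williams manifold.} arXiv:2004.08921.
\end{thebibliography}
\end{document}
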